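\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mtheorem}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Vac}{\mathbb{V}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\z}{\mathfrak{z}}
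\newcommand{\cG}{\check{G}}
\newcommand{\cH}{\check{H}}
\newcommand{\cg}{\check{\mathfrak{g}}}
\newcommand{\Sd}{\mathsf{S}}
\newcommand{\Wh}{\mathsf{W}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\Ran}{\mathrm{Ran}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\DS}{\mathrm{DS}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Locs}{\mathrm{Loc}^{\mathrm{spec}}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\ICoh}{\mathrm{IndCoh}_{\mathrm{Nilp}}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\ins}{\mathrm{ins}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\Cob}{\mathbf{Cob}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Moore--Tachikawa TQFTs and geometric Langlands duality}
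\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Moore--Tachikawa variety, chiral algebra of class $\mathcal S$, chiral homology, geometric Langlands correspondence, multiplication kernel, Coulomb branch}

\begin{abstract}
The Moore--Tachikawa varieties of a simply-connected complex semisimple group $G$ are quantized by Arakawa's chiral algebras of class $\mathcal S$. Physicists have made two predictions about the conformal blocks of these algebras. They should supply the product of D-modules on $\Bun_G$ that is Langlands dual to the tensor product, and on the sphere they should recover a Coulomb branch. We prove precise forms of both predictions for every $G$.

To be specific, let $\V_n$ be the algebra attached to a sphere with $n$ boundary circles, and let $X$ be any smooth projective curve. The chiral homology of $\V_n$ on $X$ forms a D-module $\K_n$ on $\Bun_G^n$. We show that its Langlands transform is the direct image, along the small diagonal, of a sheaf that is independent of $n$ and is a shift of the structure sheaf over the irreducible local systems. It follows that $\K_3$ is a multiplication kernel, and that the $\K_n$ define a two-dimensional TQFT on cuspidal D-modules. For $X=\PP$ and $n\geq 3$, we deduce that the chiral homology of $\V_n$ is the graded dual of the coordinate ring of the Hamiltonian reduction of $n$ nilpotent cones of the Langlands dual group.
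\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Motivation and context}
Let $G$ be a simply-connected complex semisimple group with Langlands dual $\cG$. Moore and Tachikawa \cite{MT} conjectured that $G$ determines a two-dimensional topological quantum field theory (TQFT) whose values are Hamiltonian symplectic varieties. Ginzburg--Kazhdan and Braverman--Finkelberg--Nakajima constructed, as an affine scheme, its value $W_n$ on a sphere with $n$ boundary circles; see \cite{BFN}. Crooks and Mayrand \cite{CM1,CM2} trace the TQFT axioms to the abelian group scheme of centralizers over a Kostant slice: the pair of pants comes from the graph of its multiplication. They propose a program of attaching further TQFTs to Lie-theoretic data, and of relating these to the theory of Moore and Tachikawa.

The same group scheme governs the Hitchin fibration of a smooth projective curve $X$. Its multiplication induces addition in the Hitchin fibers, and Fourier--Mukai duality turns convolution on these fibers into the tensor product. This suggests that the Moore--Tachikawa theory should answer a basic question about the geometric Langlands equivalence
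\[
\LL:D(\Bun_G)\overset{\cong}\longrightarrow\ICoh(\LS_{\cG}).
\]
Which operation on D-modules corresponds to the tensor product of sheaves on $\LS_{\cG}$? For a torus, the answer is convolution. For semisimple $G$, the stack $\Bun_G$ has no group law, and one needs a D-module on $\Bun_G^3$ to stand in for its graph. Kontsevich and Odesskii \cite{KO} call such objects \textit{multiplication kernels}.

There is a natural candidate. Arakawa \cite{Ara} quantized $W_n$ to a conformal vertex algebra $\V_n$, the \textit{chiral algebra of class $\mathcal S$}, with $n$ commuting Kac--Moody symmetries at the critical level. Gaiotto and Witten \cite[Section 9]{GW} expect these algebras to be dual to the diagonal of $\LS_{\cG}^n$, and they examine the case $G=\mathrm{SL}_2$. In rank one and genus zero, analytic kernels were derived in this way by Gaiotto \cite{Gaiotto} and studied rigorously by Klyuev--Raman \cite{KR}. Rank one is special because $\V_3$ is then a free $\beta\gamma$-system, which relates it to geometric theta-lifting \cite{Lys}. No comparable description is available for general $G$.

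A second prediction concerns $X=\PP$. The scheme $W_n$ is the Higgs branch of a three-dimensional field theory. By the mirror symmetry of Benini--Tachikawa--Xie \cite{BTX}, the Coulomb branch of that theory is the Hamiltonian reduction of $\N^n$ by $\cG$, where $\N\subseteq\cg^*$ is the nilpotent cone. A general proposal of Costello--Gaiotto \cite{CG} and Costello--Creutzig--Gaiotto \cite{CCG} is that a Coulomb branch can be read off from derived invariants of the vertex algebra, such as its derived conformal blocks on the sphere.

\subsection{Main results}
Fix $X$ and a square root of its canonical bundle. Twisting $\V_n$ by $n$ principal $G$-bundles and taking chiral homology \cite{BD} gives an object
\[
\K_n\in D(\Bun_G^n).
\]
Its definition does not involve $\cG$. Write $\Delta:\LS_{\cG}\longrightarrow\LS_{\cG}^n$ for the small diagonal, and $\approx$ for an isomorphism up to a cohomological shift.

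\begin{mtheorem}\label{M1}
The object $\F\coloneqq\LL(\K_1)$ is quasi-coherent, and
\[
\LL(\K_n)\cong\Delta_*\F\qquad\text{for all }n\geq 1.
\]
One has $\F\approx\OO$ over the locus of irreducible local systems, and over all of $\LS_{\cG}$ if $X=\PP$.
\end{mtheorem}

The factor $\F$ drops out when $\K_n$ is used as an integral kernel. Call $F\in D(\Bun_G)$ \textit{$*$-extended} if it is the $*$-direct image of its restriction to some quasi-compact open substack; all cuspidal D-modules have this property. Such an $F$ can be integrated against the first variable of a kernel $\K$. We write $\langle F,\K\rangle$ for the result, using the pairing \eqref{E:pairing}. Let $\mathbf{Cat}$ be the symmetric monoidal category of DG categories and isomorphism classes of functors, and $C_{m,n}$ the connected genus-zero cobordism with $m$ inputs and $n$ outputs.

\begin{mtheorem}\label{M2}
The D-modules $\K_n$ have the following properties.
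\begin{itemize}
\item[\textup{(i)}] If $F$ is $*$-extended and $n\geq1$, then $\LL\langle F,\K_{n+1}\rangle\approx\Delta_*\LL(F)$.
\item[\textup{(ii)}] If $F$ and $F'$ are cuspidal, then $\LL\langle F\boxtimes F',\K_3\rangle\approx\LL(F)\otimes\LL(F')$.
\item[\textup{(iii)}] There is a TQFT $\eta_X:\Cob_2\longrightarrow\mathbf{Cat}$ with $\eta_X(S^1)=D(\Bun_G)_{\cusp}$, such that $\eta_X(C_{0,n})$ is the cuspidal projection of $\K_n$ for $n\geq1$, and $\eta_X(C_{1,0})$ is the Whittaker coefficient. For $m\geq 1$, the functor $\eta_X(C_{m,n})$ is a shift of the integral transform with kernel $\K_{m+n}$.
\end{itemize}
\end{mtheorem}

For instance, the Hecke eigensheaf $\mathrm{Aut}_\sigma\coloneqq\LL^{-1}(\sigma_*\C)$ of an irreducible local system $\sigma$ satisfies the multiplication formula
\[
\langle\mathrm{Aut}_\sigma,\K_3\rangle\approx\mathrm{Aut}_\sigma\boxtimes\mathrm{Aut}_\sigma .
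\]

To state the result on Coulomb branches, consider the scheme
\[
Z_n\coloneqq\{(\xi_1,\ldots,\xi_n)\in\N^n:\xi_1+\cdots+\xi_n=0\},
\]
and grade $\C[Z_n]^{\cG}$ by polynomial degree.

\begin{mtheorem}\label{M3}
If $n\geq 3$, then the chiral homology of $\V_n$ on $\PP$ vanishes in odd degrees, and
\[
H^{\ch}_{2k}(\PP,\V_n)^*\cong\C[Z_n]^{\cG}_k\qquad\text{for all }k\geq 0.
\]
\end{mtheorem}

Thus $\V_n$ sees both branches: its associated variety is the Higgs branch, and its chiral homology is dual to the functions on the Coulomb branch.

\subsection{Scope and sources of main results}
Our proofs rely on Arakawa's construction and on the proof of the geometric Langlands conjecture \cite{GLC1,GLC2,GLC3,GLC4,GLC5}. What we use is stated in Section \ref{S:GL} and Subsections \ref{SS:Arakawa} and \ref{SS:Koszul}. Theorem \ref{T:spectral} recasts the main theorem of \cite{GLC2} for chiral algebras, by means of Beilinson's spectral projector. The main new steps are Theorem \ref{T:diagonal} and the computation in Section \ref{S:P1}. The former promotes an equality of $n$ Feigin--Frenkel centers to an isomorphism of $n$ local systems. It takes place among ordinary chiral algebras, so that no higher coherence data need to be constructed.

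We treat only the algebras $\V_n$, i.e.\ genus-zero theories with maximal punctures. Main Theorem \ref{M3} is a statement about graded vector spaces. We do not address the self-Ext algebras of \cite{CCG}, or the analytic kernels of \cite{GW}.

\subsection{Organization}
Section \ref{S:chiral} contains two lemmas on chiral homology, and Section \ref{S:GL} collects results from the geometric Langlands program. In Section \ref{S:critical}, we compute the Langlands transform of the D-module attached to a chiral algebra with critical Kac--Moody symmetry. Section \ref{S:classS} applies this to $\V_n$ and constructs the TQFT. The projective line is the subject of Section \ref{S:P1}.

\section{Chiral homology}\label{S:chiral}
This section sets up integration over the Ran space. After fixing conventions in Subsection \ref{SS:conv}, we prove a cofinality lemma in Subsection \ref{SS:Ran}. Subsection \ref{SS:twist} concerns chiral algebras twisted by local systems.

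\subsection{Fundamental conventions}\label{SS:conv}
The ground field is $\C$. Our DG categories are cocomplete, and all functors and tensor products are derived. The linear dual of a complex $E$ is $E^\vee$. A shift hidden in the symbol $\approx$ never depends on a variable sheaf in the formula.

The curve $X$ is smooth, projective, and connected, with a fixed square root $\omega_X^{1/2}$. The letter $H$ denotes a pinned, simply-connected semisimple group; in applications, it is a power of $G$. Categories and functors attached to a product of groups are the tensor products of those attached to the factors. We write $\tau$ for the pinned involution of $H$ that acts on weights by $-w_0$, and for the involutions that it induces.

\subsection{Unital sheaves on the Ran space}\label{SS:Ran}
Let $\Ran$ be the space of non-empty finite subsets of $X$, and $\Ran^{\subseteq}$ the space of pairs $x\subseteq y$ of such subsets. Formulas involving $x$ and $y$ are always meant in families. Let $Y$ be a product of these spaces, $\mathbf E$ a DG category, and $F\in\mathbf E\otimes D(Y)$. We write $\int_YF\in\mathbf E$ for the compactly supported de Rham cohomology of $F$. Each map $f:Y'\longrightarrow Y$ induces
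\[
f_\sharp:\int_{Y'}f^!F\longrightarrow\int_YF,
\]
naturally in $F$ and compatibly with composition. Since $\Ran$ is homologically contractible \cite[Sections 3.4 and 4.3]{BD}, $\pr_\sharp$ is an isomorphism for the projection $\pr:Y\times\Ran\longrightarrow Y$.

A \textit{unital structure} on $F$ makes it functorial for inclusions of finite sets \cite[Section 11]{GLC2}. It provides a morphism $u:f^!F\longrightarrow g^!F$ whenever two maps $f,g:Y'\longrightarrow Y$ satisfy $f\subseteq g$ in each coordinate. These morphisms respect composition and pullback in $Y'$, and $u=\id$ if $f=g$. The next lemma is a variant of results in \cite[Sections 4.3 and 4.4]{BD}.

\begin{lemma}\label{L:cofinal}
Let $Y$ be $\Ran^2$ or $\Ran^{\subseteq}$, with diagonal $d:\Ran\longrightarrow Y$. If $F$ is unital, then $d_\sharp:\int_{\Ran}d^!F\longrightarrow\int_YF$ is an isomorphism.
\end{lemma}

\begin{proof}
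We work in the homotopy category of $\mathbf E$. A map $f:Y\longrightarrow Y$ with $\id\subseteq f$ defines an endomorphism $T_f\coloneqq f_\sharp\circ u$ of $\int_YF$, and $T_{fg}=T_fT_g$. Suppose that $h:Y\times\Ran\longrightarrow Y$ satisfies $\pr\subseteq h$, and that $s$ is a section of $\pr$. Then $T_{hs}=h_\sharp\circ u\circ s_\sharp$. This is independent of $s$, because $s_\sharp=\pr_\sharp^{-1}$.

We apply this observation to the sections $w=x$ and $w=y$, where $(x,y,w)$ are the coordinates on $Y\times\Ran$. Set $m(x,y)\coloneqq x\cup y$. If $Y=\Ran^{\subseteq}$, then the choice $h=(x\cup w,y\cup w)$ gives $T_{dm}=\id$. If $Y=\Ran^2$, then the choices $h=(x\cup w,y)$ and $h=(x,y\cup w)$ give $T_f=\id$ for $f=(x\cup y,y)$ and $f=(x,x\cup y)$. The composite of these two maps is $dm$, so that again $T_{dm}=\id$.

Now let $r$ be the composite $\int_YF\overset{u}\longrightarrow\int_Ym^!d^!F\overset{m_\sharp}\longrightarrow\int_{\Ran}d^!F$. We have $d_\sharp r=T_{dm}=\id$. Since $md=\id$, we also have $rd_\sharp=\id$.
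\end{proof}

By a \textit{chiral algebra}, we mean a unital chiral algebra on $X$ concentrated in degree zero. Equivalently, it is a unital factorization algebra $x\mapsto A_x$ whose restriction to $X$ is a left D-module in degree zero \cite{BD,FrG}. Its \textit{chiral homology} is
\[
C^{\ch}(X,A)\coloneqq\int_xA_x,\qquad H_i^{\ch}(X,A)\coloneqq H^{-i}C^{\ch}(X,A).
\]
For the chiral algebra of a vertex algebra, $H_i^{\ch}$ vanishes if $i<0$, and $(H_0^{\ch})^*$ is the usual space of conformal blocks \cite{BD,FBZ}.

\subsection{Twisting by local systems}\label{SS:twist}
Let $\LS_{\cH}$ be the derived stack of de Rham $\cH$-local systems on $X$. The tautological bundles define symmetric monoidal functors $\Locs_x:\Rep(\cH)_x\longrightarrow\QCoh(\LS_{\cH})$ for $x\in\Ran$, compatible with inserting trivial representations \cite[Section 17]{GLC2}. A chiral algebra $B$ with an algebraic $\cH$-action is a unital factorization algebra in $\Rep(\cH)$, and we set
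\[
\check\K(B)\coloneqq\int_x\Locs_x(B_x)\in\QCoh(\LS_{\cH}).
\]
Its fiber at $\sigma$ is the chiral homology of the twist of $B$ by $\sigma$.

Let $R_n\coloneqq\C[\cH\backslash\cH^n]$, where $\cH$ is embedded diagonally. We view $R_n$ as a constant commutative chiral algebra with an action of $\cH^n$.

\begin{lemma}\label{L:induced}
One has $\check\K(R_n)\cong\Delta_*\OO$ on $\LS_{\cH}^n$. If $\cH^n$ acts on $B$ through its first factor, then $\check\K(B\otimes R_n)\cong\Delta_*\check\K(B)$.
\end{lemma}

\begin{proof}
The chiral homology of the algebra of functions on an affine $\mathcal D_X$-scheme is the algebra of functions on its derived scheme of horizontal sections, and this holds in families; see \cite[Section 4.6]{BD} and the appendices to \cite{GLC2}. A horizontal section of the twist of $\cH\backslash\cH^n$ by $(\sigma_1,\ldots,\sigma_n)$ is a flat reduction of this local system to the diagonal subgroup. These reductions form the fiber of the affine morphism $\Delta$, which proves the first assertion.

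For the second, apply Lemma \ref{L:cofinal} to $(x,y)\mapsto\Locs_x(B_x)\otimes\Locs_y((R_n)_y)$. We obtain $\check\K(B\otimes R_n)\cong\pr_1^*\check\K(B)\otimes\Delta_*\OO$, and conclude by the projection formula.
\end{proof}

\section{Some results from the geometric Langlands program}\label{S:GL}
Nothing in this section is new. Subsection \ref{SS:equiv} records properties of the Langlands equivalence. Subsections \ref{SS:KL} and \ref{SS:Loc} concern Kac--Moody modules at the critical level and their localization.

\subsection{The Langlands equivalence}\label{SS:equiv}
Let $D(\Bun_H)$ be the category of critically twisted D-modules on the stack of $H$-bundles on $X$. The Pfaffian line bundle determined by $\omega_X^{1/2}$ identifies it with the category of ordinary D-modules. Let $\Wh:D(\Bun_H)\longrightarrow\mathrm{Vect}$ be the vacuum Whittaker coefficient \cite[Section 9]{GLC2}. If $F$ is $*$-extended from a $\tau$-stable, quasi-compact open substack $U$, set
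\begin{equation}\label{E:pairing}
\langle F,F'\rangle\coloneqq C_{\blacktriangle}\big(U,\tau F\overset{!}\otimes F'\big),\qquad F'\in D(\Bun_H).
\end{equation}
Here $C_{\blacktriangle}$ is renormalized de Rham cohomology \cite{DG1}. The functor $\langle F,-\rangle$ preserves colimits and does not depend on $U$. Cuspidal objects are $*$-extended from one fixed $U$ \cite{DG2}.

We regard $\QCoh(\LS_{\cH})$ as the full subcategory of $\ICoh(\LS_{\cH})$ generated by perfect complexes \cite{AG}. Let $\jmath:\LS_{\cH}^{\irr}\longrightarrow\LS_{\cH}$ be the open substack of irreducible local systems.

\begin{theorem}\label{T:GLC}
There is an equivalence $\LL:D(\Bun_H)\longrightarrow\ICoh(\LS_{\cH})$ \textup{\cite{GLC5}} with the following properties.
\begin{itemize}
\item[\textup{(i)}] It is $\QCoh(\LS_{\cH})$-linear, where $\Locs_x(E)$ acts on $D(\Bun_H)$ as the Hecke functor of $E\in\Rep(\cH)_x$, and $\Gamma\circ\LL\cong\Wh$ \textup{\cite{GLC1}}.
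\item[\textup{(ii)}] It intertwines the actions of the derived Satake category at each point of $X$ \textup{\cite[Section 18]{GLC2}}.
\item[\textup{(iii)}] It identifies $D(\Bun_H)_{\cusp}$ with $\jmath_*\QCoh(\LS_{\cH}^{\irr})$, and $\langle F,F'\rangle\approx\Gamma(\LL F\otimes\LL F')$ functorially in cuspidal $F$ and $F'$ \textup{\cite[Sections 1 and 2]{GLC4}}.
\end{itemize}
\end{theorem}

The \textit{cuspidal projection} is the left adjoint to the inclusion of $D(\Bun_H)_{\cusp}$; it corresponds to $\jmath^*$. We normalize $\Wh$ and then $\LL$ by shifts, so that no shift appears in Theorem \ref{T:Loc}(iii) or Theorem \ref{T:GLC}(i).

\subsection{Kac--Moody modules at the critical level}\label{SS:KL}
Let $\KL(H)$ be the unital factorization category of $H[[t]]$-integrable Kac--Moody modules at the critical level \cite[Section 2]{GLC2}. Its unit is the vacuum module $\Vac$. For $x\subseteq y$, insertion of vacuum modules is a functor $\ins_{x\subseteq y}:\KL(H)_x\longrightarrow\KL(H)_y$. Geometric Satake gives a unital, factorizable action $\star$ of $\Rep(\cH)$ on $\KL(H)$.

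Drinfeld--Sokolov reduction is a lax unital factorization functor $\DS:\KL(H)\longrightarrow\mathrm{Vect}$. Let $\z\coloneqq\Vac^{H[[t]]}$ be the Feigin--Frenkel center. For $z\in\z$, the element $z\otimes 1$ of the BRST complex is a cocycle. Feigin and Frenkel proved that
\begin{equation}\label{E:FF}
\z\longrightarrow\DS(\Vac),\qquad z\mapsto[z\otimes 1]
\end{equation}
is an isomorphism, and that $\Spec\z$ is the $\mathcal D_X$-scheme $\Op$ of $\cH$-opers; see \cite[Section 5]{GLC2}.

Let $R\coloneqq R_2=\C[\cH]$. Use one of its two $\cH$-actions for convolution and keep the other. This defines a lax unital factorization functor
\[
\Sd:\KL(H)\longrightarrow\Rep(\cH),\qquad\Sd(M)\coloneqq(\DS\otimes\id)(R\star M).
\]
The inclusion $\C\subseteq R$ identifies $\DS(M)$ with $\Sd(M)^{\cH}$.

\begin{theorem}[{\cite{FG}, \cite[Sections 5 and 6]{GLC2}}]\label{T:FLE}
The functor $\Sd$ is t-exact. The chiral algebra $\Sd(\Vac)$ is commutative, and $\mathcal P\coloneqq\Spec\Sd(\Vac)$ is a $\cH$-torsor over $\Op$ in the category of $\mathcal D_X$-schemes.
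\end{theorem}

Indeed, the fundamental local equivalence of \cite{GLC2} identifies $\Sd$ with direct image along the ind-affine morphism from monodromy-free opers to $\mathrm{pt}/\cH$, and $\mathcal P$ with the universal oper. The assertion about $\Vac$ goes back to Beilinson and Drinfeld.

\subsection{Localization}\label{SS:Loc}
There are localization functors $\Loc_x:\KL(H)_x\longrightarrow D(\Bun_H)$ for $x\in\Ran$, with coherent isomorphisms $\Loc_y\circ\ins_{x\subseteq y}\cong\Loc_x$ \cite[Sections 10 and 11]{GLC2}. Given an $H$-bundle $P$, let $M\mapsto M_P$ be the lax unital factorization functor that twists a module by $P$ and forgets the Kac--Moody action. Let $\mathcal D^{\ch}_H$ be the algebra of chiral differential operators on $H$ at the critical level; it is a unital factorization algebra in $\KL(H\times H)$.

\begin{theorem}\label{T:Loc}
The following hold functorially in $M\in\KL(H)_x$, in families over $\Ran$.
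\begin{itemize}
\item[\textup{(i)}] The functor $\Loc_x$ intertwines $\star$ with the Hecke action of $\Rep(\cH)_x$ \textup{\cite[Section 10]{GLC2}}.
\item[\textup{(ii)}] The fiber of $\Loc_x(M)$ at $P$ is, up to shift, $\int_{y\supseteq x}(\ins_{x\subseteq y}M)_P$ \textup{\cite[Section 12]{GLC2}}.
\item[\textup{(iii)}] One has $\Wh(\Loc_xM)\cong\int_{y\supseteq x}\DS(\ins_{x\subseteq y}M)$ \textup{\cite[Sections 12 and 14]{GLC2}}.
\item[\textup{(iv)}] The object $\Loc_x(M)$ is tempered, i.e.\ $\LL(\Loc_xM)\in\QCoh(\LS_{\cH})$ \textup{\cite[Sections 7, 17, and 18]{GLC2}}.
\end{itemize}
Moreover, if $\delta$ is the diagonal of $\Bun_H$, then
\begin{equation}\label{E:CDO}
\int_x\Loc_x\big((\mathcal D_H^{\ch})_x\big)\approx\delta_*\omega_{\Bun_H}.
\end{equation}
\end{theorem}

Formula \eqref{E:CDO} is the kernel form of the statement that localization to a quasi-compact open substack has a fully faithful right adjoint; see \cite[Proposition 10.1.6]{Outline} and \cite[Section 13]{GLC2}. To pass between the two forms, one uses that $\mathcal D_H^{\ch}$ is the unit of the self-duality of $\KL(H)$, and that this right adjoint is the dual of localization \cite[Sections 2 and 10.5]{GLC2}.

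\section{Chiral algebras with critical Kac--Moody symmetry}\label{S:critical}
In Subsection \ref{SS:KA}, we attach a D-module $\K(A)$ to each algebra $A$ with critical Kac--Moody symmetry. Its Langlands transform is described in Subsection \ref{SS:spectral}. Subsection \ref{SS:diagonal} treats algebras with several symmetries that share one center.

\subsection{The D-module of an algebra}\label{SS:KA}
\begin{definition}
A \textit{critical $H$-algebra} is a conformal vertex algebra $A$ with a homomorphism $\Vac\longrightarrow A$, subject to the following conditions. The conformal weights lie in $\frac12\mathbb Z$, the positive part of the Virasoro algebra acts locally nilpotently, the currents are primary of weight one, and the action of $\mathfrak h[[t]]$ integrates to $H[[t]]$.
\end{definition}

Using $\omega_X^{1/2}$, such an algebra defines a chiral algebra on $X$ \cite{FBZ}, still denoted by $A$. This is a unital factorization algebra in $\KL(H)$. No higher coherences are involved here: the sheaves $A_{X^I}$ and their restrictions to diagonals lie in the hearts of the relevant t-structures. If $H$ is a product, then Drinfeld--Sokolov reduction in one factor gives a critical algebra for the other, with the usual modified conformal vector. Set
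\[
\K(A)\coloneqq\int_x\Loc_x(A_x)\in D(\Bun_H).
\]

More generally, call a family $M_x\in\KL(H)_x\otimes\mathbf E$ \textit{unital} if it has a coherent system of morphisms $\ins_{x\subseteq y}M_x\longrightarrow M_y$. Unital factorization algebras are examples.

\begin{lemma}\label{L:fiber}
The fiber of $\K(A)$ at $P$ is $C^{\ch}(X,A_P)$, up to shift. For every unital family $M$, there is an isomorphism in $\mathbf E$,
\[
(\Wh\otimes\id)\int_x(\Loc_x\otimes\id)(M_x)\cong\int_x(\DS\otimes\id)(M_x).
\]
\end{lemma}

\begin{proof}
By Theorem \ref{T:Loc}(iii), the left-hand side is the integral over $\Ran^{\subseteq}$ of
\[
(x\subseteq y)\mapsto(\DS\otimes\id)(\ins_{x\subseteq y}M_x).
\]
This sheaf is unital: one enlarges $y$ by the lax unitality of $\DS$, and $x$ by the unitality of $M$. Lemma \ref{L:cofinal} replaces its integral with the integral over $x=y$, which is the right-hand side. The first assertion follows in the same way from Theorem \ref{T:Loc}(ii).
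\end{proof}

\subsection{The Langlands transform}\label{SS:spectral}
Lax unital factorization functors preserve unital factorization algebras. Since $\Sd$ is t-exact, $\Sd(A)$ is a chiral algebra with an action of $\cH$.

\begin{theorem}\label{T:spectral}
If $A$ is a critical $H$-algebra, then $\LL(\K(A))\cong\check\K(\Sd(A))$.
\end{theorem}

\begin{proof}
Put $\mathbf E\coloneqq\QCoh(\LS_{\cH})$. The category $\QCoh(\LS_{\cH}^2)=\mathbf E\otimes\mathbf E$ acts on $D(\Bun_H)\otimes\mathbf E$; we denote this action by a dot. Every $E\in\mathbf E$ is isomorphic to $(\Gamma\otimes\id)(\Delta_*\OO\otimes(E\boxtimes\OO))$. Theorem \ref{T:Loc}(iv) allows us to take $E=\LL(\K(A))$, and Theorem \ref{T:GLC}(i) then gives
\begin{equation}\label{E:projector}
\LL(\K(A))\cong(\Wh\otimes\id)\big(\Delta_*\OO\cdot(\K(A)\boxtimes\OO)\big).
\end{equation}

By Lemma \ref{L:induced}, $\Delta_*\OO\cong\int_x\Locs_x(R_x)$. The sheaves $x\mapsto\Locs_x(R_x)$ and $y\mapsto\Loc_y(A_y)$ are unital. Using Lemma \ref{L:cofinal} and then Theorem \ref{T:Loc}(i), we find that
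\begin{align*}
\Delta_*\OO\cdot(\K(A)\boxtimes\OO)&\cong\int_{x,y}\Locs_x(R_x)\cdot(\Loc_y(A_y)\boxtimes\OO)\\
&\cong\int_x\Locs_x(R_x)\cdot(\Loc_x(A_x)\boxtimes\OO)\cong\int_x(\Loc_x\otimes\id)(M_x),
\end{align*}
where $M_x\coloneqq(\id\otimes\Locs_x)(R_x\star A_x)\in\KL(H)_x\otimes\mathbf E$. The family $M$ is unital, because $R\star A$ is a unital factorization algebra in $\KL(H)\otimes\Rep(\cH)$. Lemma \ref{L:fiber} therefore identifies \eqref{E:projector} with
\[
\int_x(\DS\otimes\id)(M_x)=\int_x\Locs_x(\Sd(A)_x)=\check\K(\Sd(A)).\qedhere
\]
\end{proof}

\subsection{Algebras with a common center}\label{SS:diagonal}
From now on, the symbols $\Vac$, $\z$, $\Op$, $\mathcal P$, and $R_n$ refer to the group $G$. A critical $G^n$-algebra $A$ comes with $n$ homomorphisms $\mu_1,\ldots,\mu_n:\Vac\longrightarrow A$. Let $A'$ be the critical $G$-algebra obtained by Drinfeld--Sokolov reduction with respect to $\mu_2,\ldots,\mu_n$.

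The idea behind the next result is elementary. The algebra $\Sd(A)$ contains a fundamental solution for each of $n$ opers. If these opers agree, then the ratios of the solutions are constant, and constants are central.

\begin{theorem}\label{T:diagonal}
Suppose that $\mu_1,\ldots,\mu_n$ have the same restriction to $\z$. There is a $\cG^n$-equivariant isomorphism of chiral algebras
\[
\Sd(A')\otimes R_n\overset{\cong}\longrightarrow\Sd(A),
\]
where $\cG^n$ acts on $\Sd(A')$ through its first factor. Consequently, $\LL(\K(A))\cong\Delta_*\LL(\K(A'))$.
\end{theorem}

\begin{proof}
Set $B\coloneqq\Sd(A)$, viewed as a left D-module on $X$. We construct a homomorphism $R_n\longrightarrow B$, show that it is central, and then apply descent.

Applying $\Sd$ to $\Vac^{\otimes n}\longrightarrow A$ gives a $\cG^n$-equivariant homomorphism of chiral algebras
\[
\phi:\OO(\mathcal P)^{\otimes n}\longrightarrow B.
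\]
On invariants, it is the map $\DS(\Vac^{\otimes n})\longrightarrow\DS(A)$. By \eqref{E:FF}, this sends the copy $z^{(i)}$ of $z\in\z$ in the $i$th tensor factor to the class $[\mu_i(z)\otimes 1]$. Our hypothesis thus implies that $\ker\phi$ contains all differences $z^{(i)}-z^{(j)}$. The kernel is an ideal, so that $\phi$ factors through the algebra of functions on the ordinary fiber product $\mathcal P\times_{\Op}\cdots\times_{\Op}\mathcal P$. As $\mathcal P$ is a $\cG$-torsor in $\mathcal D_X$-schemes, the formula
\[
(pg_1,\ldots,pg_n)\mapsto\cG\cdot(g_1,\ldots,g_n)
\]
defines a horizontal, $\cG^n$-equivariant morphism from this fiber product to the constant $\mathcal D_X$-scheme $\cG\backslash\cG^n$. We obtain an equivariant homomorphism of chiral algebras $\psi:R_n\longrightarrow B$.

Suppose that $c\in R_n$. Since $\psi(c)$ is a horizontal section of $B$, the Lie$^*$ bracket with $\psi(c)$ is a morphism of D-modules
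\[
\beta:\OO_X\boxtimes B\longrightarrow i_*B
\]
on $X^2$, where $i$ is the diagonal embedding. Let $\partial$ be a local coordinate vector field on the first copy of $X$. It annihilates the sections $1\boxtimes b$, and it acts injectively on $i_*B\cong B\otimes\C[\partial]$. Hence $\beta(1\boxtimes b)=0$. These sections generate $\OO_X\boxtimes B$, and so $\beta=0$. In other words, the image of $\psi$ is central.

Commuting homomorphisms extend to the tensor product of chiral algebras \cite[Section 3.4]{BD}. We therefore have a $\cG^n$-equivariant homomorphism $B\otimes R_n\longrightarrow B$, which makes $B$ an equivariant $R_n$-module. The normal subgroup $K\coloneqq\{1\}\times\cG^{n-1}$ acts simply transitively on $\Spec R_n$. By descent along the $K$-torsor $\Spec R_n\longrightarrow\mathrm{pt}$, the restricted homomorphism
\[
B^K\otimes R_n\longrightarrow B
\]
is bijective. Taking $K$-invariants replaces $\Sd$ with $\DS$ in the last $n-1$ factors, so that $B^K=\Sd(A')$. This proves the first assertion.

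Theorem \ref{T:spectral} and Lemma \ref{L:induced} now yield
\[
\LL(\K(A))\cong\check\K(\Sd(A')\otimes R_n)\cong\Delta_*\check\K(\Sd(A'))\cong\Delta_*\LL(\K(A')).\qedhere
\]
\end{proof}

\section{TQFTs from chiral algebras of class \texorpdfstring{$\mathcal S$}{S}}\label{S:classS}
We recall Arakawa's algebras in Subsection \ref{SS:Arakawa}. Subsection \ref{SS:kernels} proves Main Theorem \ref{M1}, apart from its assertion about $\PP$, and Subsection \ref{SS:TQFT} proves Main Theorem \ref{M2}. We abbreviate $\LS_{\cG}$ to $\LS$.

\subsection{Chiral quantizations of the Moore--Tachikawa varieties}\label{SS:Arakawa}
Let $\ell$ be the rank of $G$. For a dominant weight $\lambda$, let $\Vac_\lambda$ be the Weyl module induced from the irreducible $G$-module $E_\lambda$, graded so that $E_\lambda$ has degree zero.

\begin{theorem}[Arakawa \cite{Ara}]\label{T:Arakawa}
For each $n\geq 1$, there is a critical $G^n$-algebra $\V_n$ that quantizes $W_n$ and has the following properties.
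\begin{itemize}
\item[\textup{(i)}] One has $\V_2\cong\mathcal D_G^{\ch}$, and the Drinfeld--Sokolov reduction of $\V_{n+1}$ in its last factor is $\V_n$.
\item[\textup{(ii)}] The $n$ homomorphisms $\z\longrightarrow\V_n$ agree up to $\tau$.
\item[\textup{(iii)}] If $n\geq 3$, then the graded $G^n$-character of $\V_n$ is
\[
\sum_{\lambda}\Bigg(\frac{q^{\langle\lambda,\rho^\vee\rangle}\prod_{j\geq 1}(1-q^j)^{\ell}}{\prod_{\alpha>0}\big(1-q^{\langle\lambda+\rho,\alpha^\vee\rangle}\big)}\Bigg)^{n-2}\ch\big(\Vac_\lambda^{\otimes n}\big).
\]
\end{itemize}
\end{theorem}

Part (ii) is built into the construction: $\V_n$ is the BRST reduction of $\V_1^{\otimes n}$ that identifies the $n$ copies of $\z$.

We twist some of the $n$ actions by $\tau$, so that the homomorphisms in (ii) coincide. Then $\V_2$ is $\mathcal D_G^{\ch}$ with one action twisted by $\tau$. The involution $\tau$ preserves the pinning, and so commutes with $\DS$. It also acts on $\mathcal D_G^{\ch}$, so that $\V_1$ is isomorphic to its own twist. We therefore still have $\V_n'\cong\V_1$.

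\subsection{The kernels}\label{SS:kernels}
Set $\K_n\coloneqq\K(\V_n)$ and $\F\coloneqq\LL(\K_1)$. By Lemma \ref{L:fiber}, the fibers of $\K_n$ are the chiral homology complexes of the twists of $\V_n$. Theorems \ref{T:Loc}(iv) and \ref{T:diagonal} show that $\F\in\QCoh(\LS)$ and
\begin{equation}\label{E:main}
\LL(\K_n)\cong\Delta_*\F\qquad\text{for all }n\geq 1.
\end{equation}

The category $\QCoh(\LS)$ is self-dual under the pairing $\Gamma(-\otimes-)$ \cite{DG1}. Each $*$-extended $F$ thus determines $\M_F\in\QCoh(\LS)$, functorially in $F$, by the condition
\[
\langle F,\LL^{-1}E\rangle\cong\Gamma(\M_F\otimes E),\qquad E\in\QCoh(\LS).
\]
Combining this with \eqref{E:main} and the projection formula, we obtain
\begin{equation}\label{E:transform}
\LL\langle F_1\boxtimes\cdots\boxtimes F_m,\K_{m+n}\rangle\cong\Delta_*\big(\F\otimes\M_{F_1}\otimes\cdots\otimes\M_{F_m}\big)
\end{equation}
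on $\LS^n$, for all $*$-extended $F_1,\ldots,F_m$. If $n=0$, then $\Delta_*$ means $\Gamma$.

\begin{proposition}\label{P:F}
If $F$ is $*$-extended, then $\LL(F)\approx\F\otimes\M_F$. If $F$ is cuspidal, then $\jmath^*\M_F\approx\jmath^*\LL(F)$. In particular, $\jmath^*\F\approx\OO$.
\end{proposition}

\begin{proof}
By \eqref{E:CDO}, $\K_2\approx(\tau\times\id)\delta_*\omega_{\Bun_G}$. Base change then gives $\langle F,\K_2\rangle\approx F$, and the first assertion is \eqref{E:transform} for $m=n=1$. The second is a restatement of Theorem \ref{T:GLC}(iii). For the third, apply the first two to the cuspidal object $\LL^{-1}(\jmath_*\OO)$.
\end{proof}

This proves Main Theorem \ref{M1}, except for the claim about $\PP$. That claim is Proposition \ref{P:P1}.

\begin{remark}
Take $n=0$ in \eqref{E:transform}, and let the $F_i$ be delta D-modules. The result is a formula of Verlinde type. It expresses the chiral homology of any twist of $\V_m$, on any curve, as the coherent cohomology of a tensor product on $\LS$ with one factor for each boundary circle.
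\end{remark}

\subsection{Proof of Main Theorem \ref{M2}}\label{SS:TQFT}
Part (i) follows from \eqref{E:transform} for $m=1$ and the first assertion of Proposition \ref{P:F}.

Suppose that $m\geq 1$ and that $F_1,\ldots,F_m$ are cuspidal, with $\LL(F_i)=\jmath_*E_i$. Proposition \ref{P:F} gives $\F\otimes\M_{F_1}\approx\jmath_*E_1$ and $\jmath^*\M_{F_i}\approx E_i$. By the projection formula for $\jmath$, \eqref{E:transform} becomes
\begin{equation}\label{E:cusp}
\LL\langle F_1\boxtimes\cdots\boxtimes F_m,\K_{m+n}\rangle\approx\Delta_*\jmath_*(E_1\otimes\cdots\otimes E_m),
\end{equation}
functorially in the $F_i$. Since $\jmath_*(E_1\otimes E_2)\cong\jmath_*E_1\otimes\jmath_*E_2$, the case $(m,n)=(2,1)$ is (ii).

To prove (iii), write $\jmath^*\F\cong\OO[e]$. Equip $\QCoh(\LS^{\irr})$ with the product $(E,E')\mapsto E\otimes E'[-e]$, unit $\OO[e]$, coproduct $\Delta_*$, and counit $\Gamma$. This is a commutative Frobenius algebra in $\mathbf{Cat}$, the Frobenius relation being the projection formula for $\Delta$. It therefore defines a TQFT \cite{Kock}, whose value on $C_{m,n}$ is
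\[
E_1\boxtimes\cdots\boxtimes E_m\mapsto\Delta_*(E_1\otimes\cdots\otimes E_m)[(1-m)e].
\]
Let $\eta_X$ be its transport to $D(\Bun_G)_{\cusp}$. The value on $C_{0,n}$ is $\Delta_*\OO[e]$, which corresponds to the cuspidal projection of $\K_n$ by \eqref{E:main}. The value on $C_{1,0}$ corresponds to $\Wh$ by Theorem \ref{T:GLC}(i). The assertion for $m\geq 1$ is \eqref{E:cusp}. \qed

\section{The projective line and Coulomb branches}\label{S:P1}
We now take $X=\PP$. Subsection \ref{SS:Koszul} describes the Langlands equivalence in terms of Koszul duality, and Subsection \ref{SS:Ftrivial} determines $\F$. After a dimension estimate in Subsection \ref{SS:ci}, we prove Main Theorem \ref{M3} in Subsection \ref{SS:M3}.

\subsection{Koszul duality}\label{SS:Koszul}
Set $\Lambda\coloneqq\Sym(\cg^*[1])$ and $S\coloneqq\Sym(\cg[-2])$. Then $\LS=\Spec(\Lambda)/\cG$, and quasi-coherent sheaves are $\cG$-equivariant $\Lambda$-modules. We regard $S$ as $\C[\cg^*]$, with linear functions in cohomological degree two, and grade $\C[\N]$ and $\C[Z_n]$ accordingly. Let $\mathbf S$ be the category of equivariant $S$-modules supported on $\N$, with monoidal structure $\otimes_S$. Let $j:\mathrm{pt}/G\longrightarrow\Bun_G$ be the open substack of trivial bundles, and $\iota:\mathrm{pt}\longrightarrow\Bun_G$ the corresponding smooth morphism. We use the following known facts.
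\begin{itemize}
\item[(a)] The functor $\kappa\coloneqq\Hom_\Lambda(\C,-)$ is an equivalence from $\Lambda$-modules with finite-dimensional cohomology to perfect $S$-modules. It induces an equivalence $\ICoh(\LS)\cong\mathbf S$ \cite[Section 12]{AG}.
\item[(b)] The derived Satake category is monoidally equivalent to $\mathbf S$, and $\kappa$ turns its action on $\ICoh(\LS)$ into the regular action. The endomorphism algebra $H^*(BG)$ of its unit is identified with $S^{\cG}$ \cite{BF}, \cite[Section 12]{AG}.
\item[(c)] The functor $\mathbf S\longrightarrow D(\Bun_G)$, $T\mapsto T\star j_!\C$ is an equivalence. This is due to V.~Lafforgue; see \cite[Section 3.1]{Ber}.
\end{itemize}

Let $\M$ be the coherent sheaf with $\kappa(\M)=\C[\N]$. The module $\C[\N]$ is resolved by the self-dual Koszul complex on homogeneous generators $p_1,\ldots,p_\ell$ of $S^{\cG}$. Hence
\begin{equation}\label{E:selfdual}
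\kappa(\M^\vee)\cong\Hom_\Lambda(\M,\C)\cong\Hom_S(\C[\N],S)\approx\C[\N],
\end{equation}
and so $\M^\vee\approx\M$. As $\Lambda^\vee\approx\Lambda$, we also have $\Hom_\Lambda(\M,\Lambda)\approx\M$.

\begin{lemma}\label{L:M}
One has $\LL(\iota_!\C)\approx\M$.
\end{lemma}

\begin{proof}
Put $E\coloneqq\kappa\LL(j_!\C)$. By (b), (c), and Theorem \ref{T:GLC}(ii), the functor $T\mapsto T\otimes_SE$ is an autoequivalence of $\mathbf S$. Thus $E$ is invertible. Its image under the monoidal functor $\C\otimes_S-:\mathbf S\longrightarrow\Rep(\cG)$ is then a shift of the trivial representation, because $\cG$ has no non-trivial characters.

On the other hand, $\iota_!\C\approx j_!\C\otimes_{H^*(BG)}\C\cong\C[\N]\star j_!\C$. It follows that
\[
\kappa\LL(\iota_!\C)\approx E'\coloneqq\C[\N]\otimes_SE.
\]
The object $\iota_!\C$ is compact, so that $E'$ is perfect over $S$, and in particular bounded below. Moreover, $\C\otimes_{\C[\N]}E'\approx\C$. The augmentation ideal of $\C[\N]$ lies in degrees at least two. The bar construction then shows that $\C\otimes_{\C[\N]}-$ preserves the lowest non-zero cohomology group of a bounded-below module. Consequently, the lowest cohomology group of $E'$ is spanned by an invariant class. This class defines a morphism from a shift of $\C[\N]$ to $E'$. Its cone is bounded below and is killed by $\C\otimes_{\C[\N]}-$, and so vanishes.
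\end{proof}

\subsection{The sheaf \texorpdfstring{$\F$}{F}}\label{SS:Ftrivial}
The D-module $F_0\coloneqq\iota_*\C$ is $*$-extended and $\tau$-invariant, and $\langle F_0,-\rangle=\iota^!$.

\begin{proposition}\label{P:P1}
In $\QCoh(\LS)$, one has $\M_{F_0}\approx\M$ and $\F\approx\OO$.
\end{proposition}

\begin{proof}
If $E$ is perfect, then Lemma \ref{L:M} gives
\[
\iota^!\LL^{-1}E\approx\Hom(\M,E)\cong\Gamma\big(\Hom_\Lambda(\M,\Lambda)\otimes E\big)\approx\Gamma(\M\otimes E).
\]
The two outer terms preserve colimits, so they agree for all $E\in\QCoh(\LS)$. This is the first assertion.

Since $\iota$ is smooth, the left adjoint of $\iota_*$ is a shift of $\iota^!$. For $E\in\QCoh(\LS)$, we deduce that
\[
\Hom(E,\LL F_0)\approx(\iota^!\LL^{-1}E)^\vee\approx\Gamma(\M\otimes E)^\vee\cong\Hom_{\QCoh}(E,\M^\vee).
\]
Proposition \ref{P:F} shows that $\LL F_0\approx\F\otimes\M$ is quasi-coherent. The Yoneda lemma now implies that $\F\otimes\M\approx\M^\vee\approx\M$.

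Set $U\coloneqq\C\otimes_\Lambda\F$ and $Y\coloneqq\C\otimes_\Lambda\M$, so that $U\otimes Y\approx Y$. By \eqref{E:selfdual}, the cohomology of $Y$ is non-zero, bounded above, and finite-dimensional in each degree. The same must then hold for $U$. Cancelling the Poincar\'e series of $Y$ in the domain $\mathbb Z((t))$ shows that $U$ has one-dimensional cohomology. The powers of the augmentation ideal of $\Lambda$ give a finite filtration of $\F$ whose graded pieces are finite sums of shifts of $U$. Thus $\F$ is bounded, and Nakayama's lemma shows that $\F\approx\Lambda$. This isomorphism can be chosen equivariantly, as $\cG$ is semisimple.
\end{proof}

The proof of Main Theorem \ref{M1} is now complete.

\subsection{A complete intersection}\label{SS:ci}
Let $Q_n\subseteq(\cg^*)^n$ be the subspace on which $\xi_1+\cdots+\xi_n=0$. The scheme $Z_n$ is cut out of $Q_n$ by the $n\ell$ functions $p_a(\xi_i)$.

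\begin{lemma}\label{L:ci}
If $n\geq 3$, then these functions form a regular sequence in $\C[Q_n]$.
\end{lemma}

\begin{proof}
Suppose first that $n=3$. Charbonnel and Moreau \cite{ChM} prove that the nilpotent bicone is a complete intersection. That is, the coefficients of the binary forms $p_a(s\xi_1+t\xi_2)$, $1\leq a\leq\ell$, form a regular sequence in $\C[\cg^*\times\cg^*]$. Our functions are the values of these forms at $(s,t)=(1,0)$, $(0,1)$, and $(-1,-1)$. Each form has degree at least two, and the three evaluations are linearly independent on binary forms of such a degree. Our functions are therefore part of a regular sequence, and $\dim Z_3=2\dim\cg-3\ell$.

For $n>3$, consider the projection $Z_n\longrightarrow\N^{n-3}$ to the last $n-3$ factors. Its fiber over zero is $Z_3$, and every irreducible component of the cone $Z_n$ contains zero. Hence
\[
\dim Z_n\leq\dim Z_3+(n-3)(\dim\cg-\ell)=\dim Q_n-n\ell.\qedhere
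\]
\end{proof}

\subsection{Proof of Main Theorem \ref{M3}}\label{SS:M3}
With our grading conventions, the theorem reads as follows.

\begin{theorem*}
If $n\geq 3$, then the cohomology of $C^{\ch}(\PP,\V_n)^\vee$ is isomorphic to $\C[Z_n]^{\cG}$ as a graded vector space.
\end{theorem*}

\begin{proof}
By Lemma \ref{L:fiber}, $C^{\ch}(\PP,\V_n)\approx\langle F_0^{\boxtimes n},\K_n\rangle$. Equation \eqref{E:transform} and Proposition \ref{P:P1} then give
\[
C^{\ch}(\PP,\V_n)\approx\Gamma(\LS,\M^{\otimes n})=\big(\M^{\boxtimes n}\otimes_{\Lambda^{\otimes n}}\Lambda\big)^{\cG}.
\]
Now dualize, and use $\Lambda^\vee\approx\Lambda$ and the Koszul duality $\kappa_n$ for $\Lambda^{\otimes n}$. The result is
\[
C^{\ch}(\PP,\V_n)^\vee\approx\Hom_{\Lambda^{\otimes n}}\big(\M^{\boxtimes n},\Lambda\big)^{\cG}\cong\Hom_{S^{\otimes n}}\big(\C[\N^n],\kappa_n(\Lambda)\big)^{\cG}.
\]
On generators, multiplication $\Lambda^{\otimes n}\longrightarrow\Lambda$ is the sum map $(\cg^*)^n\longrightarrow\cg^*$, whose kernel is $Q_n$. We may thus write $\Lambda^{\otimes n}=\Sym(Q_n[1])\otimes\Lambda$, in such a way that the module $\Lambda$ becomes $\C\otimes\Lambda$. Since $\Hom_\Lambda(\C,\Lambda)\approx\C$, it follows that $\kappa_n(\Lambda)\approx\C[Q_n]$. Resolve $\C[\N^n]$ by the self-dual Koszul complex on the functions $p_a(\xi_i)$. Lemma \ref{L:ci} then yields
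\begin{equation}\label{E:shift}
C^{\ch}(\PP,\V_n)^\vee\approx\C[Z_n]^{\cG}.
\end{equation}

It remains to see that the shift in \eqref{E:shift} is zero. The right-hand side begins in degree zero, and $H_i^{\ch}$ vanishes for $i<0$. It therefore suffices to exhibit a non-zero conformal block of $\V_n$ on $\PP$. We follow the argument of Li \cite{Li}.

In Theorem \ref{T:Arakawa}(iii), the term $\lambda=0$ is $1+q\,\ch(\mathfrak g^{\oplus n})+O(q^2)$. A term with $\lambda\neq 0$ begins with $E_\lambda^{\otimes n}$ in a positive weight, and continues in integer steps. The weights of $\V_n$ are thus non-negative, its weight-zero space is $\C$, and its weight-one space has no $G^n$-invariants. The Virasoro operator $L_1$ commutes with $G^n$, and so kills the weight-one space. The span of the positive weight spaces is then a module over $\mathfrak{sl}_2=\mathrm{span}(L_{-1},L_0,L_1)$. It follows that $\V_n$ is spanned by quasi-primary vectors and their derivatives.

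The fields that are regular on $\PP\setminus\{0\}$ therefore act at $0$ through the modes $a_{(k)}$, where $a$ is quasi-primary of some weight $h$ and $k\leq 2h-2$. Let $\epsilon:\V_n\longrightarrow\C$ be the projection to weight zero. For homogeneous $v$, the vector $a_{(k)}v$ has weight zero only if $v$ has weight $k+1-h<h$. Such a $v$ is a sum of quasi-primary vectors of weight less than $h$ and their derivatives. Quasi-primary vectors of different weights have vanishing two-point function, so that $\epsilon(a_{(k)}v)=0$. Hence $\epsilon$ is a non-zero conformal block.
\end{proof}

Let $d_1,\ldots,d_\ell$ be the polynomial degrees of $p_1,\ldots,p_\ell$. Main Theorem \ref{M3} and Lemma \ref{L:ci} have the following consequence.

\begin{corollary}
If $n\geq 3$, then
\[
\sum_{k\geq 0}\dim H^{\ch}_{2k}(\PP,\V_n)\,q^k=\prod_{a=1}^{\ell}(1-q^{d_a})^n\cdot\sum_{k\geq 0}\dim\C[\cg^{\,n-1}]^{\cG}_k\,q^k .
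\]
\end{corollary}

We close with three cases in which Arakawa \cite{Ara} identifies $\V_n$. The series follow from the classical Hilbert series for invariants of traceless matrices.
\begin{itemize}
\item[(i)] If $G=\mathrm{SL}_2$ and $n=3$, then $\V_n$ is the $\beta\gamma$-system on $(\C^2)^{\otimes 3}$. The series is $1$, in agreement with the vanishing of $H^*(\PP,\omega^{1/2})$.
\item[(ii)] If $G=\mathrm{SL}_2$ and $n=4$, then $\V_n$ is the simple affine vertex algebra $L_{-2}(D_4)$. The series is $(1+q^3)/(1-q^2)^2$, the Hilbert series of the Kleinian singularity of type $D_4$.
\item[(iii)] If $G=\mathrm{SL}_3$ and $n=3$, then $\V_n=L_{-3}(E_6)$. The series is $(1+q^6)/((1-q^3)(1-q^4))$, the Hilbert series of the Kleinian singularity of type $E_6$.
\end{itemize}

\end{document}
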